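\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\stm}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\prf}{\smallskip\noindent{\it Proof.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}
\begin{document}
\title{Replica symmetry breaking for the Bethe lattice Ising spin glass
to all orders near the transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The $\pm J$ Ising spin glass on a random regular graph of any degree
$c\geq3$ is solved rigorously to all orders in $T_c-T$. The free energy has a
complete asymptotic expansion, equal to the one given by the replica method
with continuous replica symmetry breaking. Up to an error smaller than any
power of $T_c-T$, the order parameter function of the regularized Gibbs
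measure rises continuously from zero to a plateau. The free energy is given
explicitly through fifth order, and the slope, breakpoint and plateau with
their first corrections. No ansatz is assumed. For $c\to\infty$ the
coefficients become those of the Sherrington--Kirkpatrick model.
\end{abstract}
\maketitle

How much of Parisi's solution \cite{MPV} of the Sherrington--Kirkpatrick (SK)
model survives when a spin has only finitely many neighbours is a central
question in the theory of spin glasses. For the SK model, continuous replica
symmetry breaking (RSB) is now a theorem \cite{Zhou,Lop}, and long series in
$T_c-T$ are available \cite{CR}. At finite connectivity the order parameter
contains the overlaps of any number of replicas, and much less is known.

The first calculations for the Bethe lattice were expansions near $T_c$
\cite{Mott}. Within the Bethe--Peierls method of Serva and Paladin \cite{SP},
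Walasek \cite{W} truncated the self-consistency equation at third order,
inserted the Parisi ansatz, and found a linear order parameter function with a
plateau. Parisi and Rizzo \cite{PR} expanded the replica free energy to fourth
order. The cavity formulation is due to M\'ezard and Parisi \cite{MP}, and a
systematic expansion of its continuous version near $T_c$ was proposed in
Ref.~\onlinecite{P17}. These calculations are not rigorous. Mathematical work
has located the transition in related models \cite{GT,CLMS} and has produced
variational formulas, for regular graphs in Ref.~\onlinecite{CP} and, quite
recently, in the hierarchical M\'ezard--Parisi form for Poisson graphs
\cite{P26,OAI}. These formulas are infima over infinite-dimensional spaces and
do not identify the optimum. Critical exponents are discussed in
Ref.~\onlinecite{BDF}. We know of no earlier proof of even the leading
amplitudes for the model below.

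In this Letter we determine the free energy and the order parameter function
of the model itself to every order in $T_c-T$. The cavity equations reduce the
free energy to a functional of the law of one overlap. This functional is
strictly convex, and a weak hierarchical field shows that the system attains
its minimum. The Hamiltonian is
\begin{equation}
\mathcal H=-\sum_{(ij)}J_{ij}\sigma_i\sigma_j ,\qquad \sigma_i=\pm1 ,
\end{equation}
where the $J_{ij}=\pm J$ are independent and symmetric. The graph is a uniform
pairing of the half-edges of $N$ vertices of degree $c=k+1\geq3$, with $N$
even; in Ref.~\onlinecite{W}, $c=2d$. Put
\begin{equation}
\theta=\tanh\beta J,\qquad t=\frac{k-\theta^{-2}}{2k(k-1)},\qquad
\kappa=ck(k-1),
\end{equation}
\[
\varphi_N=\frac1N\,\E\ln\sum_\sigma e^{-\beta\mathcal H}-\ln2-\frac c2\ln\cosh\beta J .
\]
The transition is at $t=0$, and $t=\beta_cJ\tau/\sqrt k+O(\tau^2)$ with
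$\tau=1-T/T_c$.

As is customary, the overlap law is defined after a regularization that changes
the free energy by $o(N)$. Take $V=N+A$ vertices and a uniform partial pairing
with $M=\lfloor cN/2-N^{9/10}\rfloor+A'$ edges, where $A,A'$ are independent and
uniform on $\{0,\dots,\lfloor\sqrt N\rfloor\}$. About $2N^{9/10}$ half-edges
stay open. For two configurations let $R$ be the average of $\sigma_i\sigma_i'$
over the vertices, and $q$ its average over the open half-edges.

For use in the proof we include a field depending on an integer $K\geq1$. It is
absent for $K=1$. Let $w_\alpha$, $\alpha\in\mathbb N^{K-1}$, be the weights of
the Ruelle cascade with parameters $1/K,\dots,(K-1)/K$, and let
$\alpha\wedge\alpha'$ be the depth of the last common ancestor. Put
$z_i(\alpha)=K^{-2}\sum_{j=1}^{K-1}\eta_{i,\alpha_1\dots\alpha_j}$ with
independent symmetric signs $\eta$. The regularized partition function is
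\begin{equation}\label{reg}
\mathcal Z=\sum_{\sigma,\alpha}w_\alpha\,e^{N^{2/5}g(\sigma,\alpha)}
\prod_{(ij)}\bigl(1+\sigma_i\sigma_j\tanh\beta J_{ij}\bigr)
\prod_i\frac{1+\sigma_iz_i(\alpha)}2 .
\end{equation}
Here $g$ is the perturbation of Ref.~\onlinecite{Pms}, a centred Gaussian field
with covariance
$\sum_j4^{-j}\gamma_j^2\,[\mathbf b_j\cdot(q,R,\alpha\wedge\alpha'/K)]^{p_j}$.
The pairs $(\mathbf b_j,p_j)$ enumerate $(\mathbb Q\cap[0,1/3])^3\times\mathbb N$
with $p_j\leq j$, and the $\gamma_j$ are independent and uniform on $[1,2]$.
We write $\la\cdot\ra$ for the Gibbs average, $\E$ for the average over all
disorder except $\gamma$, and $\Av_N$ for the average over $\gamma$ and over the
even sizes $N'\le N$ (small sizes being irrelevant). The order parameter function
$R_{N,\gamma}(x)$, $0<x<1$, is the quantile function of $R$ under
$\E\la\cdot\ra$ for $K=1$.

\stm{Theorem}{\it For every $k\geq2$ there are numbers $a_j$ with the following
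property. For every $n$ there are $t_n,C_n>0$ such that, for $0<t<t_n$,
\begin{equation}\label{T1}
\limsup_{N\to\infty}\Bigl|\varphi_N-\sum_{j<n}a_jt^j\Bigr|\leq C_nt^n ,
\end{equation}
\begin{equation}\label{T2}
\limsup_{N\to\infty}\ \Av_N\int_0^1|R_{N',\gamma}(x)-R_*(x)|\,dx\leq C_nt^n .
\end{equation}
The function $R_*$, which depends on $n$ and $t$, is Lipschitz, vanishes at $0$,
increases strictly on an interval $[0,x_1]$ and is constant on $[x_1,1]$. Its
graph over $[0,x_1]$ is parametrized by power series in $t$. Each coefficient
of these series, and each $a_j$, is given by a finite recursion. In particular
\begin{align}
\sum_ja_jt^j&=-\kappa\Bigl[\frac{t^3}6+\frac{17k-7}{24}\,t^4
+\frac{239k^2-406k+39}{120}\,t^5+\cdots\Bigr],\label{F}\\
R_*'(x)&=\frac12+\frac{3(k^2+6k+1)}{2c}\,t+O(t^2)\qquad(0<x<x_1),\label{slope}\\
x_1&=2ct-(3k^2+34k+7)\,t^2+O(t^3),\label{x1}\\
R_*(1)&=ct+\tfrac12c(3k-1)\,t^2+O(t^3).\label{EA}
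\end{align}}

Below, $t>0$ is small and either $K=1$ or $K\geq1/t$, so that $|z_i|\leq t$.
The limit $N\to\infty$ is taken at fixed $t$ and $K$. After this limit,
constants $C$ depend only on $k$ and on the orders of expansion.

We begin with the equations for a cluster made of one spin and its neighbours,
adapting the standard cavity argument \cite{ASS,Pspin}. Represent the graph by a
random assignment of half-edges to slots, the first $2M$ slots being paired.
Three facts are needed. First, a bounded shift of $(V,M)$ changes its law by
$o(1)$ in total variation. Second, transposing two half-edges, or adding a
vertex or an edge, changes the covariance of $N^{2/5}g$ by $O(N^{-1/10})$. By
Gaussian interpolation this affects $\E\ln\mathcal Z$ and the averages of
bounded observables by $o(1)$, while the other factors in (\ref{reg}) change by
a bounded ratio. Third, with probability $1-o(1)$ the last vertex is attached to
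$c$ uniformly chosen open half-edges of a graph with parameters $(V-1,M-c)$. The
exceptional assignments can be coupled to such graphs by $c$ transpositions. The
same holds, with $k$ in place of $c$, for the vertex that carries a randomly
chosen open half-edge.

Let $y_i$, $i\geq1$, be $\theta$ times a random sign times the spin at a random
open half-edge, chosen independently for each $i$. Let $y_0$ be a fresh copy of
$z(\alpha)$. For a finite set $S$ of replicas of even size define
\[
Q_S=\E_y\prod_{a\in S}y_1^a,\qquad \xi_S=\E_y\prod_{a\in S}y_0^a ,
\]
where $\E_y$ averages over these choices. Thus $Q_{ab}=\theta^2q_{ab}$ and
$Q_\emptyset=\xi_\emptyset=1$. Odd products have mean zero. Define $Z,W$ by
$Z\pm W=\prod_{i=0}^k(1\pm y_i)$, and $\hat Z,\hat W$ in the same way with $c$ in
place of $k$. Let $S\subset[r]=\{1,\dots,r\}$, and let $F$ be a bounded
continuous function of the $Q$'s, $\xi$'s and $R$'s of the replicas in $[r]$.
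The three facts give, up to $o(1)$,
\begin{equation}\label{cav}
\theta^{-|S|}\,\E\la FQ_S\ra=
\E\,\frac{\bigl\la F\prod_{a\in S}W^a\prod_{b\in[r]\setminus S}Z^b\bigr\ra}{\la Z\ra^r}.
\end{equation}
The right side with $\hat W,\hat Z$ and $S=\{1,2\}$ equals $\E\la FR_{12}\ra$.

The step $N\to N+2$ amounts to adding two vertices with $c$ edges each and
removing $c$ edges. The only exceptions, caused by the integer parts, occur for
a set of $N$ of density zero and cost $O(1)$ each. Summing the increments of
$\E\ln\mathcal Z$ gives
\begin{equation}\label{ass}
|\varphi_N-\Av_NP|\leq2\sup|z|+o(1),\qquad
P=\E\ln\la\hat Z\ra-\frac c2\,\E\ln\la1+y_1y_2/\theta\ra .
\end{equation}

We use two standard invariance properties of cascades \cite{Pbook}. Given the
graph, the couplings and the $\alpha$-independent part of $g$, the variance of
$\ln\mathcal Z$ is bounded in $N$, and $\alpha^1\wedge\alpha^2$ is uniform on
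$\{0,\dots,K-1\}$ under the averaged Gibbs measure. Bounded differences and
Gaussian concentration then give $\operatorname{Var}\ln\mathcal Z=O(N)$. With
this concentration, the perturbation enforces the Ghirlanda--Guerra identities
\begin{equation}\label{GG}
r\,\E\la f\chi_{1,r+1}\ra=\E\la f\ra\,\E\la\chi_{12}\ra+\sum_{b=2}^r\E\la f\chi_{1b}\ra ,
\end{equation}
up to errors whose average over $\gamma$ vanishes (Ref.~\onlinecite{Pbook},
Theorem 3.2; Ref.~\onlinecite{Pms}, Theorems 2 and 3). Here $\chi_{ab}$ is a
continuous function of $(Q_{ab},\xi_{ab},R_{ab})$, and $f$ is a function of these
triples for $a,b\leq r$.

Call a {\it limit system} any limit in law of the array formed by the sampled
spins and by independent copies of $y_0$, along a sequence $(N,\gamma)$ on which
these errors vanish. By compactness, an inequality between bounded continuous
functionals that holds in all limit systems holds after $\Av_N$, up to $o(1)$.
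The Aldous--Hoover representation \cite{Pspin} describes a replica of a limit
system by its conditional means at the sampled sites. Since $Z$ and $W$ are
affine in each $y_i$, Eq.~(\ref{cav}) and the formula for $P$ hold for these
conditional means, which we still call $y_i^a$. In the limit, (\ref{cav}) and
(\ref{GG}) extend to bounded measurable test functions.

The identities (\ref{GG}) have the following known consequences
(Ref.~\onlinecite{Pbook}, Sec.~2.4; Ref.~\onlinecite{Pms}, Theorem 4). Almost
surely $\E_y(y_1^a)^2=Q_{\max}$, the top of the support of $Q_{12}$. Moreover
\begin{equation}\label{sync}
(Q_{ab},\xi_{ab},R_{ab})_{a\ne b}\overset{\rm law}{=}
\bigl(Q(x_{ab}),\xi(x_{ab}),R(x_{ab})\bigr)_{a\neq b}.
\end{equation}
The three functions are nonnegative and nondecreasing. The exchangeable array
$x_{ab}$ has uniform entries on $[0,1]$, obeys (\ref{GG}), and is ultrametric:
$x_{ab}\geq\min(x_{ae},x_{eb})$. In our case $\xi(x)=K^{-4}\lfloor Kx\rfloor$.

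Before expanding, one must know that the order parameters are small. Give $Q_S$
and $\xi_S$ the {\it weight} $|S|/2$, and put $\ell=3k^2t$.

\stm{Lemma 1}{\it In a limit system $|Q_S|\leq2k^2t$ for $S\neq\emptyset$. For
every $n$ and small $t$, every monomial $\mathcal M$ in the $Q_S,\xi_S$ of
weight at least $2n^2$ satisfies $\E\la|\mathcal M|\ra\leq Ct^n$.}

\prf The inequality of arithmetic and geometric means gives
\[
Z^1Z^2-W^1W^2\geq\prod_{i=0}^k\sqrt{(1-(y_i^1)^2)(1-(y_i^2)^2)} .
\]
The right side is unchanged by the reflections $y_i\to-y_i$. The average of
$\la Z\ra$ over these reflections is $1$, so that of $\la Z\ra^{-2}$ is at least
$1$. Subtract (\ref{cav}) for $S=\{1,2\}$ from (\ref{cav}) for $S=\emptyset$,
taking for $F$ the normalized indicator of $Q_{12}>Q_{\max}-\delta$. On this
event $\E_y(y_1^1-y_1^2)^2\leq2\delta$. Letting $\delta\to0$ we obtain
\[
1-\theta^{-2}Q_{\max}\geq(1-t^2)(1-Q_{\max})^k .
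\]
Since $(1-Q)^k\geq1-kQ+Q^2$ on $[0,1]$, it follows that
$Q_{\max}^2\leq2k(k-1)tQ_{\max}+t^2$. Hence $Q_{\max}\leq2k^2t$, and
$|Q_S|\leq Q_{\max}$ by Cauchy--Schwarz.

Let $m_p=\E\la Q_{[p]}^2\ra$ for even $p$. If $y'$ is a further copy of $y_1$,
Eq.~(\ref{cav}) with $F=Q_{[p]}$ reads
$\theta^{-p}m_p=\E(\la y'W\ra/\la Z\ra)^p$. Expand $W$ into odd products of the
$y_i$. The terms $X_i=\la y'y_i\ra$, $1\leq i\leq k$, have $\E X_i^p=m_p$. Every
other term has $p$th moment at most $t^p+\ell^2m_p$. Since $Z$ is bounded above
and below, for $p\geq4$ and any $\delta>0$
\[
\frac{(\sum_iX_i)^p}{\la Z\ra^p}\leq\sum_iX_i^p\bigl(1+\delta+C|\la Z\ra-1|\bigr)
+C_\delta\sum_{i\neq j}X_i^{p-2}X_j^2 .
\]
If $|f|\leq1$ does not involve $y_j$, the average of $\la fy_j\ra^2$ over $y_j$
is at most $\ell$. Each term of $Z-1$ contains some $y_j$ with $j\neq i$.
Therefore
\[
\theta^{-p}m_p\leq\bigl[k(1+\delta)^2+C_\delta\sqrt t\,\bigr]m_p
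+C_\delta(t\,m_{p-2}+t^p).
\]
As $\theta^{-4}\to k^2>k$ for $t\to0$, induction gives $m_p\leq C_pt^{p/2}$ for
small $t$. Also $m_p=\E X_1^p$ decreases with $p$, and $|\xi_S|\leq t^{|S|}$.
A monomial of weight at least $2n^2$ has at least $n$ factors or a factor with
$|S|\geq4n$, and the claim follows in both cases.\eop

We now eliminate the overlaps of four and more replicas. Consider formal series
in variables $Q_S,\xi_S$, where $S$ runs over the nonempty even subsets of
$\mathbb N$, with coefficients analytic at $t=0$. A monomial may also contain
one test variable $h_{ab}$ of weight one. It is evaluated as
$h(Q_{ab},\xi_{ab},R_{ab})$ for a measurable function with $|h|\leq1$. For a
series $U$ that is symmetric in the replicas, let $U_{[r]}$ be the sum of its
terms whose set of indices is exactly $[r]$, and put
\begin{equation}\label{Lam}
\Lambda(U)=\sum_{r\geq1}\frac{(-1)^{r-1}}r\,\E\la U_{[r]}\ra .
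\end{equation}
The series $U$ is truncated here at a weight $w$, which leaves finitely many
terms. The sign $\approx$ will mean that, for every $n$ and every sufficiently
large $w$, the two sides differ by $O(t^n)$, uniformly in $K$, in $h$ and in the
limit system.

With $\triangle$ denoting symmetric difference, let
\[
T_S=\sum_{S_0\triangle S_1\triangle\cdots\triangle S_k=S}\xi_{S_0}Q_{S_1}\cdots Q_{S_k},
\]
where empty sets are allowed. Define $\hat T_S$ likewise with $c$ in place of
$k$, and put
\begin{equation}\label{Phi}
\Phi=\hat T_\emptyset-1-\frac c2\sum_{S\neq\emptyset}\theta^{-|S|}Q_S^2,\qquad
E_S=\theta^{-|S|}Q_S-T_S=-\frac1c\frac{\partial\Phi}{\partial Q_S}.
\end{equation}
For $|S|\geq4$ write $E_S=0$ as $Q_S=(T_S-kQ_S)/(\theta^{-|S|}-k)$. The
denominator does not vanish at $t=0$. Define the {\it length} of a monomial as
its number of $Q$ factors plus twice its number of $\xi$ factors; it is at most
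twice the weight. Substituting the right side for $Q_S$ increases the length,
never lowers the weight and never removes an index. Iteration therefore solves
the equations $E_S=0$, $|S|\geq4$, by formal series in the $Q_{ab}$ and the
$\xi$'s. Let $\pi$ denote substitution of this solution, and let
$L=\pi\Phi/\kappa$. Every index occurs an even number of times in each monomial
of $L$.

\stm{Lemma 2}{\it In a limit system
\begin{equation}\label{red}
P\approx\kappa\Lambda(L),\qquad
\Lambda\Bigl(\sum_{a<b}h_{ab}\frac{\partial L}{\partial Q_{ab}}\Bigr)\approx0,\qquad
\E\la h_{12}R_{12}\ra\approx-2\Lambda\Bigl(\sum_{a<b}h_{ab}\,\pi\hat T_{ab}\Bigr).
\end{equation}}

\prf The terms of $T_S$ with index set $I\supset S$ add up to
$\E_y\prod_{a\in S}W^a\prod_{b\in I\setminus S}(Z^b-1)$, and similarly for
$\hat T_S$. Taylor expansion of the logarithms in (\ref{ass}) thus gives
$P\approx\Lambda(\Phi)$. Indeed, a remainder of even order $j$ is bounded by
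$C\,\E(\la\hat Z\ra-1)^j$, or by its analogue for the edge. This is a finite sum
of averages of monomials of weight at least $j$, to which Lemma 1 applies. The
same lemma covers the difference between truncating by order and by weight.

Next let $F_S$ be a family of series that is covariant under permutations of the
replicas. We claim that
\begin{equation}\label{ward}
\Lambda\Bigl(\sum_SF_SE_S\Bigr)\approx0 .
\end{equation}
Fix a monomial $F$ of $F_S$ whose indices, together with $S$, form $[r]$. The
terms of $FT_S$ with $j$ further indices contribute to (\ref{Lam}) the quantity
$\E[\la F\prod_SW\prod_{[r]\setminus S}Z\ra(\la Z\ra-1)^j]$, with the coefficient
\[
\frac{(-1)^{r+j-1}}{r+j}\binom{r+j}j=\frac{(-1)^{r-1}}r\binom{-r}j .
\]
This is the Taylor series of the right side of (\ref{cav}), multiplied by the
coefficient that $FQ_S$ has in (\ref{Lam}). The remainders are bounded as before,
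which proves (\ref{ward}). The same computation gives
$\E\la h_{12}R_{12}\ra\approx-2\Lambda(\sum_{a<b}h_{ab}\hat T_{ab})$.

Consider the derivation
$\mathcal D=\sum_{|S|\geq4}(\theta^{-|S|}-k)^{-1}E_S\,\partial/\partial Q_S$. If a
monomial $\mathcal M$ has $j\geq1$ factors $Q_S$ with $|S|\geq4$, then
$\mathcal M-\mathcal D\mathcal M/j$ consists of longer monomials. By iteration,
every symmetric $U$ can be written as $\mathcal DU'+U''$, with $U',U''$ symmetric
and $U''$ free of such factors. Since $\pi\mathcal D=0$, we have $U''=\pi U$.
Equation (\ref{ward}) now gives $\Lambda(U)\approx\Lambda(\pi U)$, which proves
the first and third statements. The second follows from (\ref{ward}) with
$F_{ab}=h_{ab}$, because (\ref{Phi}) and the chain rule give
$\kappa\,\partial L/\partial Q_{ab}=-c\,\pi E_{ab}$.\eop

From now on fix $n$, and fix $w\geq5$ so that the errors in (\ref{red}) are
$O(t^{6n})$. Write the truncated series as $L=L_0+L_1+L_2$. Here $L_0$ is free of
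$\xi$, the terms of $L_1$ have exactly one $\xi$ factor, of the form $\xi_{ab}$,
and $L_2$ is the rest. Since $\E z^2\leq K^{-3}$ and $\E z^4\leq3K^{-6}$, the part
$L_2$ contributes $O(K^{-6})$ to (\ref{red}). The term of lowest weight in $L_1$
is $\sum_{a<b}\xi_{ab}Q_{ab}/[k(k-1)]$.

To pass from replica sums to functions, describe the law of $Q_{12}$ by
\begin{equation}
D(s)=\E\la\max(Q_{12},s)\ra,\qquad0\leq s\leq\ell .
\end{equation}
Its right derivative $\zeta$ is the distribution function of $Q_{12}$. The laws
on $[0,\ell]$ correspond to the convex functions with $0\leq D'\leq1$ and
$D(\ell)=\ell$, which we call {\it admissible}. By (\ref{sync}), $\Lambda(L_0)$
is a functional $\cL(D)$, defined for every admissible $D$.

\stm{Lemma 3}{\it Let $e_1,\dots,e_p$ be the edges of a multigraph on the
replicas. On the region $u_1\leq\dots\leq u_p$, the probability
$\Theta(u_1,\dots,u_p)$ that $x_{e_i}>u_i$ for all $i$ is a polynomial of degree
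at most one in each $u_i$. If $e_1$ lies on a cycle, it does not depend on $u_1$.}

\prf By ultrametricity, the condition with the lowest threshold on a cycle
follows from the others. Deleting such edges leaves a forest. If $r+1$ is a leaf
attached to $1$, apply (\ref{GG}) to the indicator of $x_{1,r+1}>u$. Each
resulting term involves fewer replicas and uses $u$ once, either in the factor
$1-u$ or as a threshold. Induction on the number of replicas completes the
proof.\eop

The lemma has a consequence for conditional averages. Let
$\mathcal M=\prod_if_i(x_{e_i})$ with bounded nondecreasing $f_i\geq0$. Add the
edge $12$ with threshold $x$, and let $df_i$ include the mass $f_i(0)$ at $0$.
Then $\E[\mathcal M|x_{12}=x]=-\int\partial_x\Theta\,\prod_idf_i(u_i)$. The function
$-\partial_x\Theta$ lies in $[0,1]$ and is constant in $x$ between consecutive
$u_i$. Hence, at continuity points of the $f_i$,
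\begin{equation}\label{lip}
\bigl|\E[\mathcal M|x_{12}=x]-\E[\mathcal M|x_{12}=x']\bigr|
\leq\sum_i|f_i(x)-f_i(x')|\prod_{j\neq i}\sup f_j .
\end{equation}

The proof of Lemma 3 also shows that $\Lambda$ is the usual zero-replica limit.
Draw distinct indices at random from a Parisi matrix of size $\nu$, with blocks
of size $m$ at the level of the leaf. The same recursion holds, with
$(m-1)/(\nu-r)$ and $-1/(\nu-r)$ in place of $(1-u)/r$ and $1/r$. These agree at
$\nu=0$, $m=u$, and $\binom\nu r/\nu\to(-1)^{r-1}/r$. We may therefore evaluate
$\cL$ by the algebra of Parisi matrices \cite{MPV}, in which disconnected sums
drop out and the eigenvalues are $-D(s)$. Let $A_j$, $B$ and $Y$ be the values
of $\Lambda$ on $\operatorname{tr}Q^j$, $\sum_{a,b}Q_{ab}^4$ and
$\sum_{a,b}Q_{ab}^3(Q^2)_{ab}$. Then
\[
A_j=j(-1)^{j-1}\!\int_0^\ell(D^{j-1}-s^{j-1})\,ds,\quad
B=-12\!\int_0^\ell s^2(D-s)\,ds,\quad
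Y=2\,\E\Bigl\la Q_{12}^3\!\int_0^{Q_{12}}\!\!D\,ds\Bigr\ra .
\]

To find the first terms, let $\Tr$ be the normalized trace over replicated spins.
At $\xi=0$ one has $\hat T_\emptyset=\Tr(\sum_SQ_S\prod_{a\in S}\sigma_a)^c$. Put
$\mathsf u=\sum_{a<b}Q_{ab}\sigma_a\sigma_b$, and let $\mathsf v$ be the four-spin
part of $\mathsf u^2/2$. To lowest weight, $\pi$ replaces the four-spin term by
$\lambda\mathsf v$, where
$\lambda=k(k-1)/(\theta^{-4}-k)=1+4kt+O(t^2)$. By stationarity of $\Phi$, its
corrections and the higher $Q_S$ first enter at weight six. Thus
\begin{align*}
L_0={}&t\Tr\mathsf u^2+\tfrac16\Tr\mathsf u^3+\tfrac{k-2}{24}\Tr\mathsf u^4
+\tfrac\lambda2\Tr\mathsf v^2\\
&+\tfrac{\lambda^2}2\Tr\mathsf{uv}^2+\tfrac{(k-2)\lambda}6\Tr\mathsf u^3\mathsf v
+\tfrac{(k-2)(k-3)}{120}\Tr\mathsf u^5+\cdots .
\end{align*}
The traces are evaluated by counting even multigraphs and using
$2\mathsf v=\mathsf u^2-\Tr\mathsf u^2-2\sum_{a<b}(Q^2)_{ab}\sigma_a\sigma_b$. In
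the order in which they appear, their values under $\Lambda$ are
\begin{gather*}
A_2/2,\qquad A_3,\qquad3A_4-6A_2^2+2B,\qquad(A_4-4A_2^2+2B)/4,\\
A_5-8A_2A_3+8Y,\qquad3A_5-21A_2A_3+18Y,\qquad12A_5-60A_2A_3+40Y .
\end{gather*}
Consequently
\begin{align}
\cL(D)={}&\int_0^\ell\Bigl[\frac{D^2-s^2}2-t(D-s)\Bigr]ds
+\frac{k-2+\lambda}8A_4-\frac{k-2+2\lambda}4A_2^2+\frac{k-2+3\lambda}{12}B\nonumber\\
&+\frac{k^2+1}{10}A_5-\frac{k(k+2)}2A_2A_3+\frac{k(k+4)}3Y+O(t^6).\label{Landau}
\end{align}

The next lemma controls all terms up to weight $w$. Its convexity statement is an
analogue of the convexity of the Parisi functional \cite{AC}. We write $\cL'(D)$
for the functional derivative.

\stm{Lemma 4}{\it For admissible $D$ and $\tilde D$,
\begin{equation}\label{conv}
\cL(\tilde D)\geq\cL(D)+\int_0^\ell\cL'(D)(\tilde D-D)\,ds
+\frac14\int_0^\ell(\tilde D-D)^2ds .
\end{equation}
Moreover $\cL'(D)(s)=(1+O(t))\,(D(s)-\psi_D(s))$, where $\psi_D$ has a Lipschitz
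derivative and
\begin{equation}\label{psi}
\psi_D=t+O(t^2),\quad\psi_D'=O(t),\quad\psi_D''=2c+O(t),\quad
|\psi_D'(0)|\leq C|\psi_D(0)-D(0)| .
\end{equation}
Finally $\|\psi_D-\psi_{\tilde D}\|_\infty\leq Ct\|D-\tilde D\|_\infty$.}

\prf A monomial of $L_0$ has average
$\int_{[0,\ell]^p}\Theta(\zeta(s_1),\dots,\zeta(s_p))\,ds_1\cdots ds_p$. By Lemma 3
this is a combination of integrals over $s_1<\dots<s_p$ in which each variable
carries either $ds_i$ or $dD(s_i)$. Put
\[
I_{\mathbf n}(s)=\int_{s<s_1<\dots<s_j<\ell}\ \prod_{i=1}^jD(s_i)^{n_i}\,ds_i .
\]
The span of the functions $\ell^mD(s)^iI_{\mathbf n}(s)$ is preserved by
$\int_s^\ell(\cdot)\,ds$. It is also preserved by $\int_s^\ell(\cdot)\,dD$, as one
sees by integrating by parts and using $D(\ell)=\ell$. All degrees in the
multigraph are even, so every edge lies on a cycle. By Lemma 3 the lowest
variable then carries $ds_1$, and no boundary term containing $D(0)$ arises.
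Thus $\cL$ is a linear combination of the numbers $\ell^mI_{\mathbf n}(0)$. A term
of weight $p$ has degree $m+\sum_i(n_i+1)=p$.

For $p\geq4$ the second variation of such a term in a direction $\phi$ is bounded
by $Ct^{p-3}\int\phi^2+Ct^{p-4}(\int|\phi|)^2\leq Ct\int\phi^2$. The first term of
(\ref{Landau}) has second variation $\int\phi^2$. This proves (\ref{conv}).

The first variation is
\begin{equation}\label{grad}
\cL'(D)(s)=D(s)-t+H(s,D(s);D).
\end{equation}
Each term of $H(s,y;D)$ is a product of powers of $y$ and $\ell$ and of iterated
integrals over $(0,s)$ and $(s,\ell)$, of total degree at least two. By
(\ref{Landau}), the part of degree two is
\[
-\tfrac32(k-2+\lambda)y^2+(k-2+2\lambda)A_2-(k-2+3\lambda)s^2 .
\]
Recall that $0\leq D'\leq1$. For $|y|\leq2\ell$ it follows that $H=O(t^2)$, that its
first derivatives in $s,y$ are $O(t)$, that its second derivatives are bounded,
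and that $\partial_s^2H=-2c+O(t)$. Its Lipschitz constant in $D$ for the sup norm
is $O(t)$. Define $\psi_D(s)$ as the unique root of $y-t+H(s,y;D)=0$ in this range.
Implicit differentiation gives all the assertions except the last one in
(\ref{psi}). That one follows once we show that $\partial_sH(0,D(0);D)=0$.

By continuity we may assume that the law $\mu$ of $Q_{12}$ is supported in
$[\delta,\ell]$ for some $\delta>0$. For $0\le s<\delta$ let $\mathcal V(s)$ be the
derivative at $\varepsilon=0$ of $\cL$ along the laws
$(1-\varepsilon)\mu+\varepsilon\delta_s$. Then
$\mathcal V(s)=\int\cL'(D)(u)\,[\max(s,u)-D(u)]\,du$, so $\mathcal V''=\cL'(D)$. In a
monomial, the power of $s$ is the number of edges between different classes of
the relation $x_{ab}>\varepsilon$. If there are at most two classes this number
is even, because all degrees are even. By (\ref{GG}), three given replicas lie in
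different classes with probability
$\varepsilon-\varepsilon(1-\varepsilon)=\varepsilon^2$. Hence $\mathcal V$ is an even
polynomial and $\mathcal V'''(0)=0$. Since $D$ is constant on $[0,\delta]$, this is
the required identity.\eop

The minimizer can now be constructed. By Lemma 4, the map that sends $D$ to
$\max\{s,\min_{u\geq s}\psi_D(u)\}$ is a contraction of the admissible set in the
sup norm. Let $D_*$ be its fixed point and put $\psi=\psi_{D_*}$. Then
$D_*(0)=\min\psi$, and (\ref{psi}) gives
\[
0\leq\psi(0)-D_*(0)\leq\ell\,|\psi'(0)|\leq C\ell\,(\psi(0)-D_*(0)).
\]
Hence $\psi'(0)=0$ and $D_*=\max(s,\psi)$. Let $s_*$ be the point where
$\psi(s)=s$. The law that corresponds to $D_*$ has density $\psi''=2c+O(t)$ on
$[0,s_*]$ and one atom, at $s_*$, of mass $1-x_1$ with $x_1=\psi'(s_*)$. The
derivative $\cL'(D_*)$ vanishes on $[0,s_*]$. Beyond $s_*$ it is nonnegative, and
there $D\geq s=D_*$ for every admissible $D$. So (\ref{conv}) yields
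\begin{equation}\label{min}
\cL(D)\geq\cL(D_*)+\tfrac14\|D-D_*\|_2^2 .
\end{equation}

To expand $D_*$, put $\hat s=s_*/t$ and $f(v)=D_*(s_*v)/t$ for $0\leq v\leq1$. By
(\ref{grad}) they satisfy
\begin{equation}\label{rec}
f=1+t\,\mathcal G(\hat s,f,t),\qquad\hat s=f(1).
\end{equation}
The map $\mathcal G=-H/t^2$ is built from products and integrations. It is
polynomial in $(\hat s,f)$ and analytic in $t$. Apply the analytic implicit
function theorem at $t=0$, $f=\hat s=1$, in $C[0,1]$ for uniqueness and in
$C^2[0,1]$ for regularity. It shows that $\hat s$, $f$ and $\cL(D_*)$ are
convergent power series in $t$. Each iteration of (\ref{rec}) determines one more
order, and the coefficients of $f$ are polynomials in $v$.

It remains to show that the system selects $D_*$. Stationarity alone cannot do
this, since solutions with finitely many steps are also stationary. Here we use
the field $z$. Fields that break replica symmetry explicitly go back to
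Ref.~\onlinecite{PV}, and their cascade form, combined with synchronization, is a
main tool of Refs.~\onlinecite{Mou,CM}. In the present problem the field forces
the overlap to increase at each of its levels, which gives a stability inequality
at each of them.

\stm{Lemma 5}{\it If $K=\lceil t^{-n}\rceil$, every limit system has
$\cL(D)\leq\cL(D_*)+C/K$.}

\prf Conditioning on $x_{12}$, write the contributions of $L_0$ and $L_1$ to the
second relation in (\ref{red}) as $\int_0^1hg_0\,dx$ and $\int_0^1hg_1\,dx$. By
(\ref{lip}), $g_0$ is a function of $Q(x)$, and $g_1$ is a function of
$(Q(x),\xi(x))$. For a nonnegative Lipschitz $h(Q)$, the first integral is the
derivative of $\cL$ along the laws of $Q_{12}+\varepsilon h(Q_{12})$ at
$\varepsilon=0$. The derivative of $D(s)$ along these laws is
$\E\la h(Q_{12})\mathbf 1_{Q_{12}\geq s}\ra$. Therefore
\[
g_0(x)=\Gamma(Q(x)),\qquad\Gamma(s)=\int_0^s\cL'(D)(u)\,du .
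\]
Further, $g_1=-\xi/[2k(k-1)]+\tilde g$, where $|\tilde g|\leq CtK^{-3}$ and, by
(\ref{lip}),
\[
|\tilde g(x)-\tilde g(x')|\leq Ct\,|\xi(x)-\xi(x')|+CK^{-3}|Q(x)-Q(x')| .
\]
Taking for $h$ the sign of $g_0+g_1$ gives
\begin{equation}\label{L1}
\int_0^1|\Gamma(Q(x))+g_1(x)|\,dx\leq CK^{-6}.
\end{equation}

In each interval $(j/K,(j+1)/K)$ choose a continuity point $u_j$ of $Q$ at which
the integrand is at most $CK^{-5}$. Put $d_j=Q(u_{j+1})-Q(u_j)\geq0$. Since
$\xi(u_{j+1})-\xi(u_j)=K^{-4}$,
\[
\Gamma(Q(u_{j+1}))-\Gamma(Q(u_j))+CK^{-3}d_j\geq
\Bigl(\frac1{2k(k-1)}-Ct\Bigr)K^{-4}-CK^{-5}>0 .
\]
In particular $d_j>0$. By the mean value theorem there is a point $s_j$ strictly
between $Q(u_j)$ and $Q(u_{j+1})$ with $\cL'(D)(s_j)\geq-CK^{-3}$, and so
$D(s_j)\geq\psi_D(s_j)-CK^{-3}$. Also $u_j\leq\zeta(s_j)\leq u_{j+1}$, so every
number in $[0,1]$ is within $2/K$ of some $\zeta(s_j)$.

Suppose that $\psi_D-D$ has a positive maximum $\Delta$, attained at $s$. The
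convex function $D$ lies above its tangent at $s_j$, and $\psi_D$ lies above its
tangent at $s$. Hence, for every $j$,
\[
\Delta\leq CK^{-3}+\ell\,|\psi_D'(s)-\zeta(s_j)| .
\]
If $\psi_D'(s)\geq0$, a suitable $j$ gives $\Delta\leq C/K$. If $\psi_D'(s)<0$, then
$\psi_D-D$ decreases strictly on $[0,s]$, so $s=0$. In that case
$|\psi_D'(0)|\leq C\Delta$ by (\ref{psi}), and $j=0$ gives $\Delta\leq C/K$ again.
We have shown that $\cL'(D)\geq-\delta$ on the whole of $[0,\ell]$, with
$\delta=C/K$.

Since $D_*\geq s$, this gives $\int\cL'(D)(D_*-s)\,ds\geq-\delta\ell^2$. Since
$D(s)-s=\E\la(Q_{12}-s)_+\ra$, it also gives
\[
\int_0^\ell\cL'(D)(D-s)\,ds\leq\ell\,\E\Bigl\la\int_0^{Q_{12}}(\cL'(D)+\delta)\,ds\Bigr\ra
\leq\ell\,\E\la\Gamma(Q_{12})\ra+\delta\ell^2 .
\]
By (\ref{L1}), $\E\la\Gamma(Q_{12})\ra=O(K^{-3})$. The lemma follows from
(\ref{conv}) with $\tilde D=D_*$.\eop

\noindent{\it Proof of the Theorem.} Take first $K=\lceil t^{-n}\rceil$. By
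(\ref{red}), (\ref{min}) and Lemma 5, every limit system has
$P=\kappa\cL(D_*)+O(t^n)$. Since $\sup|z|\leq1/K$, Eq.~(\ref{ass}) gives
\begin{equation}\label{val}
\limsup_{N\to\infty}|\varphi_N-\kappa\cL(D_*)|\leq Ct^n .
\end{equation}
This is (\ref{T1}), with $a_j$ the Taylor coefficients of $\kappa\cL(D_*)$. Those
with $j<n$ do not depend on $n$ or $w$, because $\varphi_N$ does not.

Now take $K=1$. Write the right side of the third relation in (\ref{red}) as
$\int_0^1h\rho\,dx$. Here $\rho(x)$ is a fixed linear combination of averages of
monomials in the $Q(x_{ab})$, conditioned on $x_{12}=x$. By (\ref{lip}) it is a
function of $Q(x)$. We may therefore take for $h$ the sign of $R-\rho$, which gives
$\int|R-\rho|\,dx\leq Ct^n$. Let $Q_*(x)$ be the quantile function that belongs to
$D_*$, and define $R_*$ as the function $\rho$ computed with $Q_*$. Using the same
array $x_{ab}$ for both, and writing $\phi=D-D_*$, we get
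\[
\int_0^1|\rho-R_*|\,dx\leq C\int_0^1|Q-Q_*|\,dx=C\|\phi'\|_1 .
\]
Extend $\phi$ by zero beyond $\ell$. The total variation of $\phi'$ is at most $2$,
so comparison with a difference quotient gives
$\|\phi'\|_1\leq2\delta+2\|\phi\|_1/\delta$ for every $\delta>0$. Thus
$\|\phi'\|_1^4\leq C\|\phi\|_2^2$. By (\ref{red}) and (\ref{min}), every limit
system satisfies
\[
\Bigl(\int_0^1|R-R_*|\,dx\Bigr)^4\leq C\bigl(P-\kappa\cL(D_*)\bigr)+C't^n .
\]
After $\Av_N$ the right side is $O(t^n)+o(1)$, by (\ref{ass}) and (\ref{val}).
Jensen's inequality gives (\ref{T2}) with exponent $n/4$, which suffices because
$n$ is arbitrary.

Each monomial of $\pi\hat T_{12}$ has odd degree only at the replicas $1$ and $2$,
so it contains a path between them. By ultrametricity one of its factors is at
most $Q_{12}$. Hence $R_*(0)=0$. Moreover
$\pi\hat T_{ab}=cQ_{ab}+ck(Q^2)_{ab}+\cdots$, so that
\begin{equation}\label{Rstar}
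R_*(x)=cQ_*(x)-2ck\int_0^{Q_*(x)}D_*\,ds+\cdots .
\end{equation}
By (\ref{lip}), the increments of the omitted terms are at most $Ct^2$ times those
of $Q_*$. Thus $R_*$ has the stated shape. At $x=\psi'(s_*v)$, Lemma 3 expresses
$R_*$ through iterated integrals of $D_*'$, split at $s_*v$. With (\ref{rec}) this
gives the parametrization by power series.

Finally we compute the coefficients. At $D=\max(s,t)$ and $s<t$, the functional
derivatives of $A_5$, $A_2A_3$ and $Y$ are $20t^3$, $-10t^3$ and $2t^3+24ts^2$. By
(\ref{Landau}), the equation $\cL'(D_*)=0$ on $[0,s_*]$ becomes
\begin{align*}
D_*={}&t+\tfrac32(k-2+\lambda)D_*^2-(k-2+2\lambda)A_2+(k-2+3\lambda)s^2\\
&-\tfrac13(23k^2+38k+6)t^3-8k(k+4)ts^2+O(t^4).
\end{align*}
Iteration gives $D_*=b_0+b_2s^2+O(t^4)$, with
\begin{align*}
b_0&=t+\tfrac12(5k-3)t^2+\tfrac12(11k^2-26k+5)t^3,\qquad b_2=c-(5k^2+20k+3)t,\\
s_*&=t+\tfrac12(7k-1)t^2+\tfrac12(15k^2-54k-3)t^3+O(t^4).
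\end{align*}
The expansion of $f$ converges in $C^2$, so $\psi''=2b_2+O(t^2)$. This and
(\ref{Rstar}) give (\ref{slope})--(\ref{EA}). Further, up to $O(t^5)$,
\[
-A_2=s_*^2-\tfrac43b_2s_*^3=t^2+\tfrac13(17k-7)t^3+\tfrac1{12}(239k^2-514k+39)t^4 .
\]
As a functional of the law, $\cL$ does not depend on $\ell$. At the minimum only
the $t$-dependence of its coefficients has to be differentiated, which gives
$d\cL(D_*)/dt=A_2/2-\frac92kt^4+O(t^5)$. Integration yields (\ref{F}).\eop

The limit of infinite connectivity provides a check on the coefficients. With
$J^2=1/k$ and $k\to\infty$ one has $kt\to\tau-\tau^2/2$. The series (\ref{F})
becomes $-\tau^3/6-11\tau^4/24-7\tau^5/10+\cdots$. The slope, breakpoint and plateau
become $\frac12+\frac32\tau$, $2\tau-4\tau^2$ and $\tau+\tau^2$ to the orders shown.
These are the SK values \cite{CR}. At finite $k$, the leading terms $x_1=2ct$ and
$\theta^{-2}Q_*(x)=kx/(2c)$ are the breakpoint and the function
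$\beta_c^2J^2\mu(x)$ predicted in Ref.~\onlinecite{W}.

We conclude that the continuous Parisi scheme is correct to all orders in $T_c-T$
on random regular graphs of every degree $c\geq3$. Averaging over the sign of one
bond at a time shows that $\varphi_N$ is nonpositive and nonincreasing in $\theta$.
By (\ref{T1}) it therefore tends to zero for $t\leq0$, and the transition is of
third order. A function with $m$ values lies at $L^1$ distance at least
${\rm const}\cdot t^2/m$ from $R_*$. So the number of RSB steps needed to describe
the overlap, if finite, grows faster than any power of $1/(T_c-T)$. The Theorem
does not assert that the series converge, and it does not exclude gaps in the
overlap law that are smaller than every power of $t$. Equation (\ref{T1}) concerns
the unperturbed model, whereas (\ref{T2}) concerns the regularized measure,
averaged over sizes. No claim is made for hypercubic lattices.

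\end{document}
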